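# Strong characterization of the half-space KPZ line ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study line ensembles on $[0,\infty)$ that have the one-sided Brownian Gibbs property with exponential interaction and an arbitrary bounded sequence of boundary drifts. For every $t>0$ we construct such an ensemble whose top curve is asymptotic to $-x^2/2t$, and prove that every other one is obtained from it by an independent random vertical shift. For alternating drifts and $t\ge 1$ we identify it with the half-space KPZ line ensemble of Das and Serio. That ensemble is therefore determined, up to a vertical shift, by its Gibbs property and the leading-order decay of its top curve.

## 1. Introduction and main result

### 1.1. Half-space Gibbsian line ensembles

Many height functions in the Kardar–Parisi–Zhang (KPZ) class are the top curve of an infinite sequence of random curves whose law is invariant under an explicit local resampling. Corwin and Hammond constructed such ensembles for the Airy process [CH14] and the KPZ equation [CH16]. More recently they have been constructed for models with a boundary [BCD, DY, DS]. This paper concerns the ensemble attached to the KPZ equation on a half-line.

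Let $\mathcal L=\{\mathcal L_k\}_{k\ge1}$ be random continuous functions on $[0,\infty)$. We say that $\mathcal L$ has the *half-space Gibbs property* with drifts $\vec\alpha=(\alpha_i)_{i\ge1}$ if the following holds for all $N$ and $b$. Given everything else, the first $N$ curves on $[0,b]$ are independent Brownian motions $B_i$, run backwards from their values at $b$ and reweighted by
$$\exp\Big(\sum_{i=1}^N\alpha_iB_i(0)-\sum_{i=1}^N\int_0^be^{B_{i+1}(x)-B_i(x)}dx\Big),\qquad B_{N+1}=\mathcal L_{N+1}.\tag{1.1}$$

The main example comes from the stochastic heat equation with a Robin boundary condition,
$$\partial_t\mathcal Z=\tfrac12\partial_x^2\mathcal Z+\mathcal Z\xi,\qquad \partial_x\mathcal Z(0,t)=(\alpha-\tfrac12)\mathcal Z(0,t),\qquad \mathcal Z(\cdot,0)=\delta_0,\tag{1.2}$$
where $\xi$ is space-time white noise. For $\alpha\in\mathbb R$ and $t\ge1$, Das and Serio [DS, Theorem 1.2] constructed the *half-space KPZ line ensemble* $\mathcal H^{\alpha,t}$. After the reflection $x\mapsto-x$, it has these properties:

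- **(HS-1)** $\mathcal H_1^{\alpha,t}$ has the law of $\log\mathcal Z(\cdot,t)$.
- **(HS-2)** $\mathcal H^{\alpha,t}$ has the half-space Gibbs property with drifts $\alpha_i=(-1)^i\alpha$.

Two kinds of characterization are known for Gibbsian line ensembles. The first takes the entire law of the top curve as input. It was proved for non-intersecting curves in [DM], and for a class of interactions containing $e^x$ in [Dim]. Das and Serio used the latter result to show that (HS-1) and (HS-2) determine $\mathcal H^{\alpha,t}$.

The second kind takes only the shape of the top curve at infinity. Aggarwal and Huang [AH] proved such a *strong characterization* for the Airy line ensemble. Its half-space analogue at zero temperature was posed as a problem in [BCD], and work on it by Aggarwal, Das and Huang is announced in [DS]. Its full-space analogue at positive temperature was conjectured by Dauvergne and Syed [DSy, Conjecture 1.8]. We treat the case of a boundary at positive temperature.

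**Theorem 1.1.** *Fix $\alpha\in\mathbb R$ and $t\ge1$. Suppose that $\mathcal L$ has the half-space Gibbs property with drifts $(-1)^i\alpha$, and that*
$$\mathcal L_1(x)/x^2\to-1/(2t)\quad\text{in probability as }x\to\infty .$$
*Then $\mathcal L$ has the law of $\mathcal H^{\alpha,t}+\zeta$, where $\zeta$ is a real random variable independent of $\mathcal H^{\alpha,t}$.*

*Remark 1.2.* Every ensemble $\mathcal H^{\alpha,t}+\zeta$ of this form satisfies the hypotheses. If also $\mathcal L_1(0)$ has the law of $\log \mathcal Z(0,t)$, then the characteristic function of $\zeta$ equals $1$ near the origin, so $\zeta=0$.

*Remark 1.3.* Theorem 2.3 below gives existence and uniqueness for every $t>0$ and every bounded sequence of drifts. The restriction $t\ge1$ in Theorem 1.1 is only the range in which [DS] constructs $\mathcal H^{\alpha,t}$. We also prove that $\mathcal H^{\alpha,t}$ is tail trivial, and that its $k$-th gap is $\log(k/t)+o(1)$ in every $L^p$, uniformly up to the boundary.

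We now describe the proof. In full space, stationarity and integration by parts give the exact identity $\mathbb E e^{\mathcal L_{k+1}-\mathcal L_k}=k/t$ for the KPZ line ensemble [DSy]. The boundary destroys stationarity, and for general drifts we have no solvable ensemble to compare with. Instead we use the Gibbs property to transmit information from the top curve to the lower ones through an elliptic equation. For a tail trivial ensemble, the means $m_k=\mathbb E[\mathcal L_1+\dots+\mathcal L_k]$ approximately solve the Toda equation
$$-m_k''=\exp(m_{k+1}-2m_k+m_{k-1}),\qquad m_0=0 .\tag{1.3}$$
The top curve supplies the Cauchy datum $m_1$, but only up to an error $o(x^2)$. We prove a Liouville theorem showing that this forces the $k$-th mean gap to be $\log(k/t)+O(k^{-1/20})$ everywhere.

We then couple two ensembles through Langevin dynamics. The drifts cancel in the difference, and the mean distance between corresponding gaps becomes an approximately subharmonic function that vanishes as $k\to\infty$. We show that it vanishes identically.

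Several of the ideas come from earlier work.

- The relation to the Toda equation and the integration by parts formula appear, in full space, in [DSy].
- Log-concavity was used for line ensembles by Wu [Wu].
- Our three-point maximum principle is in the tradition of Korevaar [Kor] and Ishii–Lions [IL]. Hung, Liu and Trudinger [HLT] recently used three-point functions for second derivative estimates.
- The improvement of flatness follows the scheme of Savin [Sav].
- Coupling Langevin dynamics to prove uniqueness of Gibbs states is due to Funaki and Spohn [FS]. Its use for gaps is related to the gap monotonicity of [AH].

One use of Theorem 1.1 is in proving convergence to $\mathcal H^{\alpha,t}$. A subsequential limit can now be identified from its Gibbs property, a rough parabolic estimate, and the one-point law at the boundary.

### 1.2. Outline of the paper

Section 2 contains the definitions, the general theorem and two basic lemmas. Section 3 studies approximate solutions of (1.3) and states the coupling lemma. Section 4 proves the main results. Section 5 supplies the proofs deferred from Sections 2.3 and 3.4.

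## 2. Definitions, main result and basic lemmas

Throughout, $\vec\alpha$ is a bounded sequence, $A_k=\alpha_1+\dots+\alpha_k$, and $\theta=1/t>0$. Constants $C$ may depend on $\vec\alpha$ and $\theta$ and may change from line to line. We write $\Delta a_k=a_{k+1}-2a_k+a_{k-1}$. Primes denote derivatives in the spatial variable.

### 2.1. The half-space Gibbs property

**Definition 2.1.** Let $N\in\mathbb N$ and $b>0$. *Boundary data* $\vec y$ consist of $y_1,\dots,y_N\in\mathbb R$ and $y_{N+1}\in C([0,b])$. Put $B_i(x)=y_i+W_i(b-x)$ for $i\le N$, where the $W_i$ are independent standard Brownian motions, and put $B_{N+1}=y_{N+1}$. We write $\mathbb P^{N,b,\vec y}$ for the law of these curves reweighted by (1.1) and normalized.

**Definition 2.2.** Let $\mathcal L$ be a random element of $C(\mathbb N\times[0,\infty))$, and let $\mathcal F_{N,b}=\sigma(\mathcal L_i(x):i>N\text{ or }x\ge b)$.

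- $\mathcal L$ is *Gibbsian* if, for all $N$ and $b$, the conditional law of its first $N+1$ curves on $[0,b]$ given $\mathcal F_{N,b}$ is $\mathbb P^{N,b,\vec y}$. Here $y_i=\mathcal L_i(b)$ for $i\le N$ and $y_{N+1}=\mathcal L_{N+1}|_{[0,b]}$.
- $\mathcal L$ is *tail trivial* if $\mathcal T=\bigcap_N\mathcal F_{N,N}$ is trivial.
- $\mathcal L$ has *curvature $\theta$* if $\mathcal L_1(x)/x^2\to-\theta/2$ in probability.

We use two standard facts about a Gibbsian ensemble.

- **(F1)** Its regular conditional law given $\mathcal T$ is almost surely Gibbsian and tail trivial [Dyn].
- **(F2)** If it is tail trivial, then its conditional law given $\mathcal F_{N,N}$ almost surely converges weakly to its law. This is backward martingale convergence.

### 2.2. Main result

**Theorem 2.3.** *For every bounded $\vec\alpha$ and every $\theta>0$ there is a tail trivial Gibbsian ensemble $\mathcal E$ of curvature $\theta$ with $\mathbb E\,\mathcal E_1(0)=0$. Every Gibbsian ensemble of curvature $\theta$ has the law of $\mathcal E+\zeta$, with $\zeta$ a real random variable independent of $\mathcal E$. Moreover, for all $p\ge1$ and $k\ge1$,*
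$$\sup_{x\ge0}\big\|\mathcal E_{k+1}(x)-\mathcal E_k(x)-\log(\theta k)\big\|_p\le C_pk^{-1/20}.$$

**Corollary 2.4.** *If $\alpha_i=(-1)^i\alpha$ and $t\ge1$, then $\mathcal H^{\alpha,t}$ has the law of $\mathcal E$ plus a deterministic constant.*

Together these statements give Theorem 1.1.

### 2.3. Basic lemmas

Call a law *basic* if it is Gibbsian and tail trivial, or if it is one of the laws $\mathbb P^{N,b,\vec y}$. In the second case the statements below concern $k\le N$ and points of $[0,b]$. Set
$$S_k=\sum_{i\le k}\mathcal L_i,\quad G_k=\mathcal L_{k+1}-\mathcal L_k,\quad m_k=\mathbb ES_k,\quad g_k=\mathbb EG_k=\Delta m_k,\quad u_k=\mathbb Ee^{G_k}.$$
The next two lemmas are proved in Section 5.1.

**Lemma 2.5.** *A basic law has the following properties.*

*(i) Its finite-dimensional marginals are log-concave. If $Y=\sum_ia_i(\mathcal L_i(x)-\mathcal L_i(y))$ is a finite sum, then $\log\mathbb Ee^{Y-\mathbb EY}\le\frac12|x-y|\sum_i a_i^2$.*

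*(ii) The suprema of $|\mathcal L_k|$ and $e^{G_k}$ over compact intervals are integrable. The function $m_k$ is $C^2$, with $-m_k''=u_k$ and $m_k'(0)=-A_k$.*

**Lemma 2.6.** *For $p,D\ge1$ there are constants $M_p$ and $C_{p,D}$ such that the following holds under any basic law. If $I$ is a compact interval of length $\delta\le D$ and $M=\int_Iu_k\ge M_p$, then*
$$\big\|e^{|G_k(x)-g_k(x)|}-1\big\|_p\le C_{p,D}\,(M^{-1/2}+\delta^{1/2})\qquad\text{for }x\in I.$$

## 3. Key lemmas

Section 3.1 turns the means into an approximate solution of (1.3). Sections 3.2 and 3.3 are deterministic and study such solutions at large and small scales. Section 3.4 states the coupling lemma.

### 3.1. An approximate Toda equation

**Definition 3.1.** Functions $f_0=0$ and $f_k\in C^2$, $k\ge1$, form an *approximate solution* with constant $C_0\ge1$ if the following two conditions hold for $k\ge1$.

- **(S)** $-f_k''\ge\exp(\Delta f_k-C_0k^{-1/4})-\theta k^{3/4}/100$.
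- **(T)** Suppose that $U\ge\theta k/8$ and that $f_k(y)\le f_k(x)+f_k'(x)(y-x)-\frac U2(y-x)^2$ for all $y$ in some interval of length $C_0k^{-1/2}$ containing $x$. Then $\Delta f_k(x)\ge\log U-C_0k^{-1/4}$.

We use the same term when $x$ and $k$ range over bounded intervals.

**Lemma 3.2.** *There are bounded even functions $c_k$, with $c_0=0$ and $|\Delta c_k|\le Ck^{-1/4}$, such that $f_k(x)=m_k(|x|)-c_k(x)$ is an approximate solution for every basic law. The $c_k$ and $C_0$ depend only on $\vec\alpha$ and $\theta$.*

*Proof.* Let $A^+$ be the piecewise cubic function that agrees with $A$ at the perfect squares and has zero derivative there. Put $A^-=A-A^+$. Both sequences have bounded increments, and
$$|A_k^+|\le Ck,\qquad|\Delta A_k^+|\le Ck^{-1/2},\qquad|A_k^-|\le Ck^{1/2}.$$
For a large constant $K$ let $\delta_k^\pm=Kk^{\pm1/4}$, and define
$$c_k(x)=\sum_\pm A_k^\pm\,\delta_k^\pm e^{-|x|/\delta_k^\pm}.$$
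The $i$-th derivative in $k$ of $\delta_k^\pm e^{-|x|/\delta_k^\pm}$ is $O(\delta_k^\pm k^{-i})$, uniformly in $x$. Hence $|\Delta c_k|\le Ck^{-1/4}$.

Since $c_k'(0+)=-A_k=m_k'(0)$, the even function $f_k$ is $C^2$. For $K$ large, $|f_k''(x)+u_k(|x|)|\le\theta k^{3/4}/100$. Jensen's inequality $u_k\ge e^{g_k}$ now gives (S).

Suppose the hypothesis of (T) holds on an interval of length $2\delta=Dk^{-1/2}$. Then
$$u_k(|x|)\ge U(1-k^{-1/4}/10).$$
The interval contains a point $y$ with $|y-x|=\delta$. Taylor's formula at $y$ shows that the integral of $u_k(|\cdot|)$ between $x$ and $y$ is at least $0.4\,U\delta$. Folding at the origin gives an interval $I\ni|x|$ of length at most $\delta$ with
$$\int_Iu_k\ge0.2\,U\delta\ge\theta D\sqrt k/80 .$$
Fix $D$ large. Lemma 2.6 with $p=1$ gives $g_k(|x|)\ge\log u_k(|x|)-Ck^{-1/4}$. This proves (T) for $C_0$ large enough. ∎

We apply (T) to test functions. Suppose that $\psi$ touches $f$ from above at $(x,k)$. By this we mean that $f-\psi$ is maximal at $(x,k)$ among the levels $k,k\pm1$ and an interval of length $C_0k^{-1/2}$ with $x$ in its interior. If $-\psi_k''\ge U\ge\theta k/8$ on that interval, then
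$$\Delta\psi_k(x)\ge\log U-C_0k^{-1/4}.\tag{3.1}$$

For $\kappa>0$ put
$$P_k^\kappa(x)=-\frac{\kappa kx^2}2+\sum_{i<k}(k-i)\log(\kappa i).$$
A *model of curvature $\kappa$* is a function $\Pi_k(x)=P_k^\kappa(x)+a_1+a_2x+a_3k+a_4kx$. It satisfies $-\Pi_k''=e^{\Delta\Pi_k}=\kappa k$. If $\kappa\le2\theta$ and $v=f-\Pi$, then (S) and the inequality $e^s\ge1+s$ give
$$v_k''/k+\kappa\,\Delta v_k\le Ck^{-1/4}.\tag{3.2}$$

**Definition 3.3.** The *edge box* and the *bulk box* of size $\rho$ are
$$\mathsf E(x_0,\rho)=\{|x-x_0|\le\rho,\ 0\le k\le\rho^2\},\qquad \mathsf B(x_0,k_0,\rho)=\{|x-x_0|\le\rho k_0^{-1/2},\ |k-k_0|\le\rho\}.$$
We call $f$ *$(\eta,\kappa)$-flat* in an edge box if $|f-\Pi|\le\eta\rho^2k$ there for some model $\Pi$ of curvature $\kappa$. In a bulk box we require $|f-\Pi|\le\eta\rho^2$ instead.

### 3.2. Flatness at large scales

In this subsection $f$ is an even approximate solution on $\mathbb R\times\mathbb N$. We write $P=P^\theta$ and $\phi_k=(f_k-P_k)/k$. By (S) we have $\phi_k''\le2\theta$.

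**Lemma 3.4.** *There is a constant $C_2$ with the following property. For every $K$ there is $K'$ such that, if $N\ge1$ and $|\phi_1(x)|\le N$ for $|x|\le K'\sqrt N$, then $|\phi_k(x)|\le C_2N$ for $|x|\le K\sqrt N$ and $1\le k\le N$.*

*Proof.* Put $\Phi_k(X)=\phi_k(X\sqrt N)/N$, so that $\Phi_k''\le2\theta$.

**Step 1.** We show that there is a constant $C_1$ such that, for $|X|\le K'$ and $1\le l\le N$:

- **(a)** $\Phi_l\le C_1$ at some point of $[X-C_1,X+C_1]$;
- **(b)** if $L\ge C_1$, then either $\max_{[X-L,X+L]}\Phi_l\ge-C_1$ or $\max_{k\le l,\,\pm}\Phi_k(X\pm L)\ge\theta L^2/4-C_1$.

Let $x_0=X\sqrt N$. For (a), take $\lambda=\sqrt{\theta/l}$ and $I=\{|x-x_0|<\pi/2\lambda\}$. For a large constant $B$, put $\beta=\inf_I\phi_l-Bl$ and
$$\psi_k=P_k+k(2l-k)\log\cos\lambda(x-x_0)+Bk^2+\beta k,\qquad0\le k\le l.$$
Then $f\ge\psi$ at the levels $0$ and $l$, and near the ends of $I$. If $f-\psi$ had a negative minimum, then at that point
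$$-f_k''\le-\psi_k''\le3\theta k\sec^2\lambda(x-x_0),\qquad e^{\Delta f_k}\ge e^{\Delta\psi_k}=e^{2B}\theta k\sec^2\lambda(x-x_0).$$
This contradicts (S). So $\phi_1(x_0)\ge\beta$, which gives (a).

For (b), work on $|x-x_0|\le L\sqrt N$ with
$$\psi_k=P_k+\tfrac\theta4k(x-x_0)^2-Bk^2+\beta k,$$
$$\frac\beta N=B+\max\Big\{\max_{[X-L,X+L]}\Phi_l,\ \max_{k\le l,\,\pm}\Phi_k(X\pm L)-\frac{\theta L^2}4\Big\}.$$
Then $f\le\psi$ on the boundary. An interior positive maximum of $f-\psi$ contradicts (3.1) with $U=\theta k/2$, because $\Delta\psi_k=\log(\theta k)-2B$. So $\phi_1(x_0)\le\beta$, which gives (b).

**Step 2.** We prove that $\Phi_k\le C$ on $[2C_1,K]$, with $C$ independent of $K$. Evenness gives $\Phi_k'(X)\le2\theta X$ for $X\ge0$. Together with (a), this yields
$$\Phi_k(X)\le C_1+4\theta C_1X\qquad\text{on }[2C_1,K'].$$

Let $\delta=\min(K^{-2},\theta/1000)$. Maximize $\Phi_k(X)-\delta X^2$ over $k\le N$ and $X\in[2C_1,K']$. We may assume that the maximum is positive. Let it be attained at $(X_*,l)$, and put $M=\Phi_l(X_*)$. It suffices to bound $M$ by a constant.

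Since $\delta X_*^2\le M\le C_1+4\theta C_1X_*$, both $X_*$ and $M$ are bounded in terms of $\delta$. So for $K'$ large, all the points used below lie in $[2C_1,K']$. For $d\ge0$ and $k\le N$, maximality gives
$$\Phi_k(X_*+d)\le2M+2\delta d^2.\tag{3.3}$$

Suppose that $M\ge2C_1$. By (a), $\Phi_l\le C_1$ somewhere in $(X_*,X_*+2C_1]$. Concavity of $d\mapsto\Phi_l(X_*+d)-\theta d^2$ then gives
$$\Phi_l(X_*+d)\le M-\frac{Md}{4C_1}+\theta d^2\qquad\text{for }d\ge2C_1.\tag{3.4}$$

Apply (b) with $L=4\sqrt{M/\theta}$ and $X=X_*+2L$. By (3.4), the first alternative requires $145M-M^{3/2}/(C_1\sqrt\theta)\ge-C_1$. By (3.3), the second requires $3M\ge4M-C_1$. Both fail when $M$ is large.

**Step 3.** By Step 2 and (b), there is a constant $L$ such that every subinterval of $[2C_1,K]$ of length $2L$ contains a point where $\Phi_k\ge-C_1$. By evenness, each $X$ with $|X|\le K-2L$ lies between two such points at bounded distance, provided $K$ is large. Concavity of $\Phi_k-\theta X^2$ gives $\Phi_k(X)\ge-C$.

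The same concavity bounds $\Phi_k$ from above on $[-2C_1,2C_1]$ in terms of its values at $2C_1$ and $3C_1$. Since $K$ was arbitrary, the lemma follows. ∎

**Lemma 3.5.** *Suppose that $R^{-2}f_1(RX)\to-\theta X^2/2$ locally uniformly along a sequence $R\to\infty$. Then, along a subsequence, $\sup\{|\phi_k(x)|:|x|\le2R,\ k\le R^2\}=o(R^2)$.*

*Proof.* **Step 1.** We first extract a limit. Put
$$V^R(X,n)=R^{-4}(f-P)_{nR^2}(RX),$$
interpolated linearly in $n$. By Lemma 3.4 these functions are locally bounded. They are semiconcave in $X$, and hence locally equi-Lipschitz in $X$.

By (3.2), their averages in $X$ against a fixed smooth bump are locally uniformly semiconcave in $n>0$. These averages are therefore locally equi-Lipschitz in $n$, and so the $V^R$ are locally equicontinuous.

A subsequence converges locally uniformly on $\mathbb R\times(0,\infty)$ to a function $V$ with $|V|\le C_2n^2$ and $V_{XX}\le2\theta n$. These two bounds imply $|V_X|\le Cn^{3/2}$. It suffices to prove that $V=0$, because Lemma 3.4 controls $\phi_k$ for $k\le n_0R^2$ with $n_0$ small.

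**Step 2.** We set up a maximum principle that will show $V$ is convex in $X$. For $X_-<X_0<X_+$ put
$$p=X_0-X_-,\qquad q=X_+-X_0,\qquad h=p+q,\qquad s=h/\sqrt n .$$
With $F=V-\theta nX^2/2$, define
$$Z=F(X_0,n)-\tfrac qhF(X_-,n)-\tfrac phF(X_+,n).$$
The bound on $V_X$ gives
$$Z\le\tfrac12pq\,\theta n(1+C_3/s).\tag{3.5}$$

Choose $\Lambda\ge1$ so large that
$$\tfrac\theta2(1+C_3/s)(1+2/s)<4s^{-3}+14\Lambda\qquad\text{for all }s>0.\tag{3.6}$$
For $K\ge1$ and $\eta>0$, let $\gamma=1/(2\Lambda K^2)$ and
$$\Omega(h,n)=\theta n(1+C_3/K)+\eta n^\gamma\big[n^{3/2}/h+\Lambda(K^2n-h^2)\big].$$
We claim that
$$Z\le\tfrac12pq\,\Omega\qquad\text{whenever }s\le K.\tag{3.7}$$

Suppose not. Wherever (3.7) fails, (3.5) gives
$$\Omega<\theta n(1+C_3/s).\tag{3.8}$$
Hence $s<K$ and $\eta n^\gamma<\theta C_3$ at such points. Using (3.5) again, for small $\mu>0$ the nonempty set $\{Z-\frac12pq\Omega\ge\mu\}$ confines $(p,q,n)$ to a compact subset of $\{p,q,n>0,\ s<K\}$.

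So for small $\delta>0$, the function $Z-\frac12pq\Omega-\delta X_0^2$ attains its maximum in this set. The same function built from $F^R=V^R-\theta nX^2/2$, with $k=nR^2$ an integer, has local maxima that converge along a subsequence to such a maximizer.

**Step 3.** We derive a contradiction by varying each coordinate separately at these local maxima.

Varying $X_0$ shows that a parabola with second derivative $-(\Omega-2\delta)$ touches $F^R$ from above. By (T),
$$\Delta f_k(RX_0)\ge\log\big(R^2(\Omega-2\delta)\big)-o(1).$$

Next vary $X_+$, and multiply the inequality expressing maximality by $h/p$. It then says that $F^R(X_+,n)+\frac12hq\,\Omega$ is touched from below by an affine function of $X_+$. Thus
$$-F^R_{XX}(X_+,n)\le U_+:=\Omega+(h+q)\Omega_h+\tfrac12hq\,\Omega_{hh}.$$
The same holds at $X_-$, with $U_-$ obtained by replacing $q$ by $p$. By (S), $e^{\Delta f_k(RX_\pm)}\le R^2(U_\pm+o(1))$.

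Finally, comparing the levels $k$ and $k\pm1$ gives
$$\Delta f_k(RX_0)-\tfrac qh\Delta f_k(RX_-)-\tfrac ph\Delta f_k(RX_+)\le\tfrac12pq\,\Omega_{nn}+o(1).$$

Combine these bounds with the arithmetic–geometric mean inequality. Let $R\to\infty$ and then $\delta\to0$. We obtain $(p,q,n)$, with $s<K$ and satisfying (3.8), such that
$$\Omega e^{-pq\Omega_{nn}/2}\le\tfrac qhU_-+\tfrac phU_+=\Omega+(h+2pq/h)\Omega_h+pq\,\Omega_{hh}.$$
Since $e^{-a}\ge1-a$, $\Omega_h<0$ and $pq\le h^2/4$, it follows that
$$0\le\tfrac12\Omega\,\Omega_{nn}+\Omega_{hh}+\tfrac6h\Omega_h .$$

Direct differentiation gives
$$\Omega_{hh}+\tfrac6h\Omega_h=-\eta n^\gamma(4s^{-3}+14\Lambda),\qquad\Omega_{nn}\le\eta n^{\gamma-1}(2/s+1).$$
By (3.8), the last two displays contradict (3.6). This proves (3.7).

**Step 4.** Let $\eta\to0$ and then $K\to\infty$ in (3.7). We get $Z\le\frac12pq\,\theta n$, which says that $V$ is convex in $X$. Being bounded in $X$, it depends only on $n$.

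Suppose that $V-\chi$ has a strict local maximum at $n_0$ for some $\chi\in C^2$. Then $V^R-\chi-\delta X^2$ has local maxima tending to $(0,n_0)$. Applying (3.1) and letting $\delta\to0$ gives $\chi''(n_0)\ge0$. So $V$ is convex in $n$. The same argument with (3.2) shows that it is concave.

Thus $V$ is affine in $n$, and $|V|\le C_2n^2$ forces $V=0$. ∎

### 3.3. Improvement of flatness

**Lemma 3.6.** *There are constants $0<\eta_0\le\tau\le1/4$ and $C$ with the following property. Let $f$ be an approximate solution that is $(\eta,\kappa)$-flat in a box of size $\rho$, where $\eta\le\eta_0$ and $\kappa\in[\theta/2,2\theta]$. Assume that*

- *$\eta\ge\rho^{-1/4}$, in the case of an edge box;*
- *$\eta\ge k_0^{-1/8}$ and $1/\eta_0\le\rho\le\eta_0k_0$, in the case of a bulk box.*

*Then $f$ is $(\eta/2,\kappa')$-flat in the concentric box of size $\tau\rho$, for some $\kappa'$ with $|\kappa'-\kappa|\le C\eta$.*

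*Proof.* The constants $\tau$ and $C$ are fixed in Step 3. If no $\eta_0$ works, take a sequence of counterexamples of one type with $\eta_0\to0$ and $\kappa\to\bar\kappa$. All limits below are along subsequences of this sequence.

Let $\Pi$ be the model given by flatness. Define $V$, $w$ and $\omega$ as follows.

| Box | $x$ | $k$ | $V$ | $w$ | $\omega$ |
|---|---|---|---|---|---|
| edge | $x_0+\rho X$ | $\rho^2n$ | $(f-\Pi)/\eta\rho^4$ | $n$ | $n$ |
| bulk | $x_0+\rho k_0^{-1/2}X$ | $k_0+\rho n$ | $(f-\Pi)/\eta\rho^2$ | $1$ | $k/k_0$ |

In both cases $|V|\le w$, $\omega/w\to1$, the mesh in $n$ tends to $0$, and $k^{-1/4}\le2\eta^2w^{-1/4}$. Let $\partial_n^2$ denote the second difference quotient in $n$. Then (3.2) becomes
$$V_{XX}/\omega+\kappa\,\partial_n^2V\le C\eta w^{-1/4}.\tag{3.9}$$

**Step 1.** We find a rectangle on whose boundary $V$ converges. Put $Y=w-V\in[0,2w]$. Multiply (3.9) by $Y\vartheta^2$, where $\vartheta$ is a cutoff equal to $1$ for $|X|,|n|\le3/4$. Integrate by parts in $X$ and sum by parts in $n$. In the edge case there is no boundary term, because $Y=0$ at $n=0$. We get
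$$\int\vartheta^2\big(Y_X^2/\omega+|\partial_nY|^2\big)\le C\int Y^2/\omega+C\le C,$$
where integrals in $n$ are Riemann sums.

Hence we can choose vertical lines and lattice levels, at distances between $1/2$ and $3/4$ from the origin, along which $V$ is bounded in $H^1$. They bound a rectangle, whose lower side is $n=0$ in the edge case. The rectangles converge to a rectangle $\mathcal R$. The boundary values of $V$ converge uniformly to a continuous function $V_\partial$ with $|V_\partial|\le w$.

**Step 2.** We show that $V/w$ converges inside $\mathcal R$. A function $H=w\mathfrak h$ solves
$$H_{XX}/w+\bar\kappa H_{nn}=0$$
exactly when $\mathfrak h$ is harmonic in suitable coordinates. In the bulk case these are $(X,n/\sqrt{\bar\kappa})\in\mathbb R^2$. In the edge case they are $(X,z)\in\mathbb R\times\mathbb R^4$ with $|z|=2\sqrt{n/\bar\kappa}$. There $\mathcal R$ becomes a cylinder, and harmonic functions radial in $z$ are smooth in $(X,n)$ up to $n=0$.

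Let $\mathfrak h$ be the bounded harmonic function with boundary data $V_\partial/w$. These data are continuous, except possibly at the two points on the axis of the cylinder. Let $\mathfrak h^+$ be harmonic with continuous radial data that are at least $V_\partial/w$ and equal $1$ near those two points. In the bulk case take $\mathfrak h^+=\mathfrak h$.

For $\lambda<1$, let $\mathfrak h^+_\lambda$ be $\mathfrak h^+$ composed with multiplication by $\lambda$ in the Euclidean coordinates. It is harmonic near the closed domain. For $\delta>0$ set
$$\Psi=w(\mathfrak h_\lambda^++\mu)-\delta\chi,\qquad\chi=n^{3/2}\ \text{(edge)},\qquad\chi=n^2\ \text{(bulk)},$$
where $\mu$ is the least constant for which $V\le\Psi$ on the lattice levels of the rectangle. Equality holds at some point with $w>0$.

Suppose that this point is interior. Put $H=w\mathfrak h_\lambda^+$ and apply (3.1) with $U=k(\kappa-\eta H_{XX}/w-o(\eta))$. After division by $\eta$ we get
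$$H_{nn}-\delta\,\partial_n^2\chi\ge-H_{XX}/(\bar\kappa w)-o(1)\,w^{-1/4}.$$
The terms in $H$ cancel, and $\partial_n^2\chi\ge\frac34w^{-1/2}$. So this is eventually impossible.

The contact point therefore lies on the boundary, which gives
$$\mu\le\|\mathfrak h^+-\mathfrak h^+_\lambda\|_\infty+\delta+o(1).$$
Now let $\lambda\to1$ and $\delta\to0$, and let $\mathfrak h^+$ decrease to $\mathfrak h$. This is possible because points have zero harmonic measure. We obtain $\limsup V/w\le\mathfrak h$, uniformly for $|X|,|n|\le1/4$. The symmetric argument, with (3.9) in place of (3.1), gives the reverse inequality.

**Step 3.** Since $|\mathfrak h|\le1$, interior estimates give a bounded constant $a$ with the following property. On the rescaled box of size $\tau\rho$, the function $\mathfrak h$ is within $C\tau^3$ of
$$a_1+a_2X+a(X^2-n/\bar\kappa)\quad\text{(edge)},$$
$$a_1+a_2X+a_3n+a_4nX+a(X^2-n^2/\bar\kappa)\quad\text{(bulk)}.$$

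The terms containing $a_1,\dots,a_4$ can be absorbed into $\Pi$. Put $\kappa'=\kappa-2a\eta$. The identity
$$P_k^{\kappa'}-P_k^\kappa=a\eta kx^2+\tbinom k2\log(1-2a\eta/\kappa)$$
shows that changing the curvature to $\kappa'$ absorbs the remaining term, up to an error $o(1)$ in $V/w$.

Fix $\tau$ with $C\tau^3\le\tau^2/4$. Then $f$ is eventually $(\eta/2,\kappa')$-flat in the smaller box, which is a contradiction. ∎

**Corollary 3.7.** *There are constants $\eta_1>0$ and $C$ such that the following hold for an approximate solution $f$.*

*(i) If $f$ is $(\eta,\theta)$-flat in $\mathsf E(x_0,R)$ and $R^{-1/4}\le\eta\le\eta_1$, then it is $(C\eta+C\rho^{-1/4},\theta)$-flat in $\mathsf E(x_0,\rho)$ for all $1\le\rho\le R$.*

*(ii) If $B\ge1$, $\rho=2\sqrt k$, and $f$ is $(B\rho^{-1/4},\theta)$-flat in $\mathsf E(x_0,\rho)$, then $|\Delta f_k(x_0)-\log(\theta k)|\le C_Bk^{-1/20}$.*

*Proof.* (i) We may assume that $\rho$ exceeds a large constant. Put $\rho_i=\tau^iR$, $\eta^{(0)}=\eta$ and $\eta^{(i+1)}=\max(\eta^{(i)}/2,\rho_{i+1}^{-1/4})$. Then
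$$\sum_{i:\,\rho_i\ge\rho}\eta^{(i)}\le2\eta+C\rho^{-1/4}.$$
So Lemma 3.6 can be iterated down to the last $\rho_i\ge\rho$, and the curvature stays within $C(\eta+\rho^{-1/4})$ of $\theta$. Resetting it to $\theta$ costs an error of the same order.

(ii) The claim is immediate for bounded $k$. For large $k$, we have $|f-\Pi|\le CBk^{15/8}$ in the edge box. Hence $f$ is $(\eta,\theta)$-flat in $\mathsf B(x_0,k,k^{31/32})$ with $\eta=CBk^{-1/16}$.

Apply Lemma 3.6 with this fixed $\eta$ until the size lies in $[1,1/\eta_0]$. This takes $O(\log k)$ steps. The final curvature $\kappa$ satisfies
$$|\kappa-\theta|\le C\eta\log k,\qquad|\Delta f_k(x_0)-\log(\kappa k)|\le4\eta/\eta_0^2,$$
which proves the claim. ∎

### 3.4. A coupling lemma

The following lemma is proved in Section 5.2.

**Lemma 3.8.** *Any two tail trivial Gibbsian ensembles $\mathcal L,\tilde{\mathcal L}$ with the same drifts can be coupled so that the functions*
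$$d_k(x)=\mathbb E\big|G_k(|x|)-\tilde G_k(|x|)\big|,\qquad J_k(x)=\mathbb E\big|e^{G_k(|x|)}-e^{\tilde G_k(|x|)}\big|,\qquad J_0=0,$$
*satisfy $d_k''+\Delta J_k\ge0$ as distributions on $\mathbb R$, for every $k\ge1$.*

## 4. Proofs of Theorem 2.3 and Corollary 2.4

Theorem 2.3 rests on two propositions, which are proved in Sections 4.1 and 4.2. In this section $c=1/20$.

**Proposition 4.1.** *Consider tail trivial Gibbsian ensembles for which*
$$R^{-2}m_1(RX)\to-\theta X^2/2\quad\text{locally uniformly on }[0,\infty)\tag{4.1}$$
*along some sequence $R\to\infty$. Each of them satisfies*
$$\big\|e^{|G_k(x)-\log(\theta k)|}-1\big\|_p\le C_pk^{-c}\qquad\text{for all }x\ge0,\ k\ge1,\ p\ge1.\tag{4.2}$$
*Any two of them have the same law up to a deterministic vertical shift.*

**Proposition 4.2.** *There is a Gibbsian ensemble of curvature $\theta$.*

*Proof of Theorem 2.3.* Let $\mathcal L$ be Gibbsian of curvature $\theta$. Let $m_1$ be the mean of the top curve under the conditional law given $\mathcal T$. By (F1) and Lemma 2.5(i), the variable
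$$\mathcal L_1(x)-\mathcal L_1(0)-m_1(x)+m_1(0)$$
has second moment at most $x$. So $m_1(x)/x^2\to-\theta/2$ in probability.

Along a suitable deterministic sequence, the convergence in (4.1) therefore holds almost surely at all rational $X$. It is locally uniform, because $m_1(x)-|\alpha_1|x$ is nonincreasing by Lemma 2.5(ii).

By Proposition 4.1, the conditional law of $\mathcal L-m_1(0)$ is almost surely one fixed law, which does not depend on $\mathcal L$. Let $\mathcal E$ have this law. Then $\mathcal L-\zeta$ is independent of $\zeta=m_1(0)$ and is distributed as $\mathcal E$. Proposition 4.2 shows that $\mathcal E$ exists and has curvature $\theta$. The gap estimate follows from (4.2). ∎

### 4.1. Proof of Proposition 4.1

**Step 1.** We prove (4.2). Let $f$ be as in Lemma 3.2, and fix $x_0$. By Lemma 3.5, $f$ is $(o(1),\theta)$-flat in $\mathsf E(x_0,R)$ along a sequence $R\to\infty$.

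By Corollary 3.7(i), $f$ is then $(C\rho^{-1/4},\theta)$-flat in $\mathsf E(x_0,\rho)$ for every $\rho\ge1$, with $C$ independent of $x_0$. Part (ii) gives
$$|g_k(x)-\log(\theta k)|\le Ck^{-c}\qquad\text{for all }x\text{ and }k.$$
In particular $u_k\ge e^{g_k}\ge k/C$. Lemma 2.6 on $[x,x+Dk^{-1/2}]$, with $D$ large depending on $p$, now gives (4.2).

**Step 2.** Couple two such ensembles as in Lemma 3.8, and put $r_k=J_k/(\theta k)$. We claim that
$$r_k\le Ck^{-c},\qquad|r_k-d_k|\le Ck^{-c}\,r_k^{1-c}.\tag{4.3}$$

At a fixed point, write $a=G_k-\log(\theta k)$ and $\tilde a=\tilde G_k-\log(\theta k)$. Put $Q=|e^a-e^{\tilde a}|$ and $\Gamma=e^{|a|}+e^{|\tilde a|}-2$. Then $Q\le\Gamma$, and the mean value theorem gives
$$\big|Q-|a-\tilde a|\big|\le\Gamma Q\le\Gamma^{1+c}Q^{1-c}.$$
Since $\mathbb EQ=r_k$, Hölder's inequality and (4.2) give (4.3).

**Step 3.** We show that the gaps of the two ensembles agree. Let
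$$\varphi_\sigma(x)=(4\pi\sigma)^{-1/2}e^{-x^2/4\sigma},\qquad Y(\sigma)=\sup_{k,x}\,(\varphi_\sigma*r_k)(x).$$
The function $Y$ is finite and nonincreasing. Fix $x$ and put $F_k(\sigma)=(\varphi_\sigma*r_k)(x)$.

The functions $d_k$ and $J_k$ are bounded, so the inequality of Lemma 3.8 may be tested against $\varphi_\sigma$. Using (4.3), the bound $|\varphi_\sigma''|\le C\sigma^{-1}\varphi_{2\sigma}$ and Jensen's inequality, we obtain
$$\partial_\sigma F_k+\theta\,\Delta(kF_k)\ge\big(\varphi_\sigma''*(r_k-d_k)\big)(x)\ge-C\sigma^{-1}k^{-c}\,Y(\sigma)^{1-c}.\tag{4.4}$$

The map $F\mapsto\theta\Delta(kF_k)$ generates the birth and death chain $K_s$ on $\mathbb N$ with birth rate $\theta(k+1)$ and death rate $\theta(k-1)$. Substitution in the forward equation shows that, started from $1$, this chain has the law
$$\mathbb P(K_s=k)=k\nu^2(1-\nu)^{k-1},\qquad\nu=(1+\theta s)^{-1}.$$
Hence $\mathbb EK_s^{-1}=\nu$. By monotonicity in the starting point and Jensen's inequality, $\mathbb EK_s^{-c}\le(1+\theta s)^{-c}$ from every starting point.

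Dynkin's formula and (4.4) give
$$F_k(\sigma)\le\mathbb E\,F_{K_T}(\sigma+T)+C\,Y(\sigma)^{1-c}\int_0^T\frac{(1+\theta s)^{-c}}{\sigma+s}\,ds,\qquad K_0=k.$$
The first term tends to $0$ as $T\to\infty$, by (4.3). Therefore $Y(\sigma)\le C\sigma^{-c}Y(\sigma)^{1-c}$, that is, $Y(\sigma)\le C/\sigma$.

Since $\sqrt{4\pi\sigma}\,\varphi_\sigma\uparrow1$ as $\sigma\to\infty$, we get $\int r_k=0$. So almost surely $G_k=\tilde G_k$ for all $k$.

**Step 4.** The difference $\zeta(x)=\mathcal L_k(x)-\tilde{\mathcal L}_k(x)$ now does not depend on $k$. It therefore equals $(S_k(x)-\tilde S_k(x))/k$. By Lemma 2.5(i), $\zeta(x)-\zeta(0)$ has variance at most $4x/k$ for every $k$, so it is deterministic. Its mean is zero by Lemma 2.5(ii), since $u_1=\tilde u_1$. Thus $\mathcal L=\tilde{\mathcal L}+\zeta$ for a random constant $\zeta$.

The laws $\mathbb P^{N,b,\vec y}$ commute with vertical shifts. So (F2) shows that, for almost every value of $\zeta$, the law of $\mathcal L$ is the law of $\tilde{\mathcal L}$ shifted by that value. This proves the proposition. ∎

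### 4.2. Proof of Proposition 4.2

Let $N$ be large, $R=\sqrt N$ and $P=P^\theta$. Consider $\mathbb P^{N,R,\vec y}$ with
$$y_i=P_i(R)-P_{i-1}(R)\quad(i\le N),\qquad y_{N+1}=P_{N+1}-P_N .$$
Constants in this proof do not depend on $N$.

**Step 1.** We estimate the means. Let $f$ be as in Lemma 3.2 and $v=f-P$. For a large constant $B$ we claim that
$$|v_k(x)|\le\beta_k:=B(2N^{3/4}k-k^{7/4}),\qquad|x|\le R,\quad0\le k\le N+1.$$

At $|x|=R$ we have $|v_k|=|c_k|\le Ck^{7/4}\le\beta_k$. We also have
$$|v_{N+1}-v_N|=|c_{N+1}-c_N|\le CN^{3/4}<\beta_{N+1}-\beta_N.$$
So a positive maximum of $\pm v-\beta$ can occur only at a point with $|x|<R$ and $1\le k\le N$. Since $\Delta\beta_k\le-Bk^{-1/4}$, this contradicts (3.1) or (3.2). The claim follows.

Hence $f$ is $((R/2)^{-1/4},\theta)$-flat in $\mathsf E(x_0,R/2)$ whenever $|x_0|\le R/2$. Corollary 3.7(i) and evenness give
$$|m_1(x)-m_1(0)+\theta x^2/2|\le Cx^{7/4},\qquad1\le x\le R/2.\tag{4.5}$$
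As in Step 1 of Section 4.1, the bound (4.2) with $p=1$ holds for $x\le R/3$ and $k\le N/16$.

**Step 2.** We bound the variance of $\mathcal L_1(0)$. For $s\in[2,3]$, consider the path that starts on the first curve at $x=0$ and moves right until $x=R$. It steps from curve $k$ to curve $k+1$ at $x=s\sqrt k$ whenever $s\sqrt k\le R/3$.

Sum the increments of $\mathcal L$ along this path, and average over uniform $s$. This gives
$$\mathcal L_1(0)=\text{const}-\sum_k\int\psi_k\,d\mathcal L_k-\sum_k\int\chi_kG_k\,dx .$$
Here $\psi_k(x)$ is the probability that the path is on curve $k$ at $x$. Thus $\sum_k\psi_k=1$ and $\psi_k(x)\le\min(1,Cx^{-2})$. The function $\chi_k$ equals $k^{-1/2}$ on $[2\sqrt k,3\sqrt k]\cap[0,R/3]$ and vanishes elsewhere.

Apply the Brascamp–Lieb inequality (5.2) to the discretization of Section 5.1, and let the mesh tend to zero. We get
$$\operatorname{Var}\mathcal L_1(0)\le\sum_k\int\psi_k^2+\sum_k\int\chi_k^2\,\mathbb Ee^{-G_k}\le C+C\sum_kk^{-3/2}\le C.$$

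**Step 3.** By Steps 1 and 2 and Lemma 2.5, the ensembles $\mathcal L-m_1(0)$ are tight as $N\to\infty$. The laws of Definition 2.1 are consistent, commute with vertical shifts, and depend continuously on the boundary data. So every subsequential limit is Gibbsian. It has curvature $\theta$ by (4.5) and Lemma 2.5(i). ∎

### 4.3. Proof of Corollary 2.4

**Step 1.** We compare the chaos expansion of $\mathcal Z$ with the full-space one; a comparison of this kind is also used in [DS]. Let $p_s$ be the Gaussian density of variance $s$. The Robin heat kernel for (1.2) is
$$q_s(y,y')=p_s(y-y')+p_s(y+y')\Big(1-(2\alpha-1)\int_0^\infty e^{-(\alpha-\frac12)z-\frac{(y+y')z}s-\frac{z^2}{2s}}dz\Big).$$
The variable $\hat{\mathcal Z}(x)=\mathcal Z(x,t)/q_t(x,0)$ has mean $1$. Its $n$-th chaos kernel is
$$q_t(x,0)^{-1}\prod_{i=0}^nq_{s_{i+1}-s_i}(y_{i+1},y_i),$$
where $0=s_0<\dots<s_{n+1}=t$, $y_0=0$, $y_{n+1}=x$ and all $y_i\ge0$. See [DHT, Section 2] for both formulas.

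For $s\le t$ we have $q_s(y,y')\le Cp_s(y-y')$. For fixed $s$, the ratio $q_s(y,y')/p_s(y-y')$ tends to $1$ when $y,y'\to\infty$. It tends to $2$ when $y\to\infty$ and $y'=0$.

Substitute $y_i=z_i+s_ix/t$ and let $x\to\infty$. The kernels converge pointwise to the Brownian bridge densities, which are the chaos kernels of the normalized full-space solution at the origin. They are dominated by $C^n$ times these densities, whose squared $L^2$ norms are at most $C^n/\Gamma((n+1)/2)$. So the sheared expansions converge in $L^2$. This has two consequences.

- The shear preserves white noise, so $\hat{\mathcal Z}(x)$ converges in law to the normalized full-space solution. That solution is almost surely positive [MF]. Hence $\mathcal H^{\alpha,t}$ has curvature $1/t$.
- Shears of a fixed $L^2$ kernel of order $n\ge1$ tend weakly to zero. Hence $\hat{\mathcal Z}(x)\to1$ weakly in $L^2$.

**Step 2.** By Theorem 2.3 we may write $\mathcal H^{\alpha,t}=\mathcal E+\zeta$, with $\zeta$ independent of $\mathcal E$. On this probability space put $\hat{\mathcal Z}(x)=e^{\mathcal H_1^{\alpha,t}(x)}/q_t(x,0)$. Independence and $\mathbb E\hat{\mathcal Z}(x)=1$ give
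$$\mathbb E[\hat{\mathcal Z}(x)\mid\zeta]=e^\zeta/\mathbb Ee^\zeta\qquad\text{for every }x.$$
The weak convergence $\hat{\mathcal Z}(x)\to1$ holds on this space too, as one sees by conditioning test variables on the top curve. Hence $e^\zeta=\mathbb Ee^\zeta$ almost surely. ∎

## 5. Proofs of the lemmas from Sections 2.3 and 3.4

### 5.1. Proofs of Lemmas 2.5 and 2.6

Fix $N$, $b$ and $\vec y$, and a mesh $\varepsilon$ dividing $b$. Define
$$\mathcal U(z)=\sum_{i=1}^N\ \sum_{x\in\{0,\varepsilon,\dots,b-\varepsilon\}}\Big[\frac{(z_i(x+\varepsilon)-z_i(x))^2}{2\varepsilon}+\varepsilon e^{z_{i+1}(x)-z_i(x)}\Big]-\sum_{i=1}^N\alpha_iz_i(0),\tag{5.1}$$
with $z_i(b)=y_i$ and $z_{N+1}=y_{N+1}$. This function is uniformly convex.

The probability measure proportional to $e^{-\mathcal U}$ arises from Definition 2.1 when the integrals in (1.1) are replaced by Riemann sums. The weights are dominated by $\exp(\sum_i\alpha_iB_i(0))$. So, after linear interpolation, these measures converge weakly to $\mathbb P^{N,b,\vec y}$ as $\varepsilon\to0$, and all exponential moments of the supremum norm stay bounded. The same domination shows that $\mathbb P^{N,b,\vec y}$ is continuous in $\vec y$, with locally bounded exponential moments.

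We use the Prékopa–Leindler inequality and the Brascamp–Lieb inequality [BL]. The latter states that, for a linear functional $\ell$,
$$\operatorname{Var}\ell\le\mathbb E\big\langle\ell,(\nabla^2\mathcal U)^{-1}\ell\big\rangle.\tag{5.2}$$
We also use standard facts about a real log-concave variable $Y$ with standard deviation $\sigma>0$ [LV, Section 5]. Its density is at most $1/\sigma$, and $\|Y-\mathbb EY\|_p\le C_p\sigma$. Log-concavity is preserved by weak limits, and moments converge along such limits.

**Step 1.** We prove Lemma 2.5(i) and a concentration inequality. The discretized measure is log-concave. Applying (5.2) to all its linear tilts gives the exponential moment bound in (i).

Next let $T=\int_Ie^{G_k}$ for a compact interval $I$. We claim that, for $0<s<s'$ and $0<\lambda<1$,
$$\mathbb P(T\ge s')^{1-\lambda}\,\mathbb P(T\le s)^\lambda\le e^{-\Theta(s',s)},\qquad\Theta(s',s)=(1-\lambda)s'+\lambda s-(s')^{1-\lambda}s^\lambda.\tag{5.3}$$
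In the discretization $T$ is a Riemann sum and $\mathcal U-T$ is convex. So Hölder's inequality gives
$$\mathcal U((1-\lambda)z'+\lambda z)\le(1-\lambda)\,\mathcal U(z')+\lambda\,\mathcal U(z)-\Theta(T(z'),T(z)).$$
For $s<s'$, the function $\Theta$ increases in $s'$ and decreases in $s$. The Prékopa–Leindler inequality now gives (5.3).

These properties pass to weak limits. For (5.3), use the open events with strict inequalities and the continuity of $\Theta$. They therefore hold for $\mathbb P^{N,b,\vec y}$ and, by (F2), for every basic law.

**Step 2.** We prove Lemma 2.5(ii). By (i), the means of the curves are continuous. Fix $x\in I$, let $\delta=|I|$, and put
$$Y=G_k(x)-g_k(x),\qquad\beta=\sup_I|G_k-g_k-Y|,\qquad T_0=\int_Ie^{g_k}.$$
Then
$$|Y-\log(T/T_0)|\le\beta,\qquad\mathbb P(\beta\ge r\sqrt\delta)\le Ce^{-r^2/C}.\tag{5.4}$$
The second bound follows from (i) by chaining, which also shows that $\sup_I|\mathcal L_k|$ is integrable.

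If $\mu$ is a median of $T$, then (5.3) with $\lambda=1/2$ gives
$$\mathbb P(|\sqrt T-\sqrt\mu|\ge r)\le4e^{-r^2}.\tag{5.5}$$
By (5.4) and (5.5), $\sup_Ie^{G_k}$ is integrable. Hence $u_k$ is finite and continuous.

Let $\varphi$ be smooth with compact support in $[0,b)$. Consider the derivative of $\mathcal U$ in the direction that adds $\varphi$ to each of the first $k$ curves. It has mean zero. Letting $\varepsilon\to0$, and then averaging over the boundary data if the ensemble is infinite, we obtain
$$-\int m_k\varphi''-m_k(0)\varphi'(0)=\int u_k\varphi+A_k\varphi(0).$$
This is the weak form of $-m_k''=u_k$ with $m_k'(0)=-A_k$.

**Step 3.** We prove Lemma 2.6. Put $\epsilon=M^{-1/2}+\delta^{1/2}$. Since $M=\mathbb ET$, (5.5) gives $|\sqrt M-\sqrt\mu|\le2$. For $M$ large, (5.4) and (5.5) show that
$$|Y-\log(\mu/T_0)|\le C\epsilon\qquad\text{with probability at least }1/2 .$$

The density bound for log-concave variables gives $\sigma\le C\epsilon$. Chebyshev's inequality then gives $|\log(\mu/T_0)|\le C\epsilon$. Thus
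$$\|Y\|_{2p}\le C_p\epsilon,\qquad|Y|\le C\epsilon+\beta+|\log(T/\mu)|.$$

The positive moments of $T/\mu$ are bounded, by (5.5). For $r\ge4$, apply (5.3) with $s'=\mu$, $s=\mu e^{-r}$ and $\lambda=1/r$. This gives
$$\mathbb P(T\le\mu e^{-r})\le(2e^{-\mu/3})^r.$$
So $\mathbb E(T/\mu)^{-4p}\le C_p$ once $M\ge M_p$. Hence $\|e^{|Y|}\|_{2p}\le C_{p,D}$. The lemma now follows from $e^{|Y|}-1\le|Y|e^{|Y|}$. ∎

### 5.2. Proof of Lemma 3.8

Fix $N$, $b$ and two sets of boundary data, with discretized energies $\mathcal U$ and $\tilde{\mathcal U}$. Run
$$dz=-\nabla\mathcal U(z)\,ds+\sqrt2\,dW,\qquad d\tilde z=-\nabla\tilde{\mathcal U}(\tilde z)\,ds+\sqrt2\,dW$$
with the same Brownian motion $W$. By uniform convexity the pair has a stationary law, and its marginals are the two discretized measures.

Write $D_k=G_k-\tilde G_k$ and $E_k=e^{G_k}-e^{\tilde G_k}$, with $E_0=0$. The noise and the drifts $\alpha_i$ cancel in the difference. For $k<N$ and mesh points $x<b$ we obtain
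$$\varepsilon^{-1}\partial_sD_k=\partial_\varepsilon^2D_k+\Delta E_k .$$
Here $\partial^2_\varepsilon$ is the second difference quotient in $x$, with the Neumann convention $D_k(-\varepsilon)=D_k(0)$.

Since $D_k$ and $E_k$ have the same sign, for almost every $s$ we have
$$\varepsilon^{-1}\partial_s|D_k|\le\partial_\varepsilon^2|D_k|+\Delta|E_k| .$$
In stationarity, the right side therefore has nonnegative mean.

Sum this against a smooth even function $\varphi\ge0$ supported in $(-b,b)$, and move $\partial_\varepsilon^2$ onto $\varphi$. The term at $x=0$ is negligible because $\varphi'(0)=0$. A subsequential limit as $\varepsilon\to0$ is a coupling of the two finite-volume laws that satisfies
$$\mathbb E\int_0^b\big(|D_k|\varphi''+\varphi\,\Delta|E_k|\big)\,dx\ge0\tag{5.6}$$
for all such $\varphi$ and all $k<N$.

The set of couplings satisfying (5.6) is compact and has closed graph as a function of the boundary data. So one coupling can be selected measurably. Sample $\mathcal L$ and $\tilde{\mathcal L}$ independently, and resample their first $N$ curves on $[0,N]$ using the selected coupling. This gives a coupling of the two infinite ensembles that satisfies (5.6).

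Finally, take a subsequential limit as $N\to\infty$. The marginals are fixed, so Lemma 2.5(ii) supplies uniform integrability and (5.6) persists for all $k$ and $\varphi$. Since $d_k$ and $J_k$ are even, even test functions suffice. ∎
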